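\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\begin{document}
\title[Convex hypersurfaces of constant Levi curvature]{A characterization of the sphere among convex hypersurfaces of constant Levi curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected, smooth real hypersurface in $\mathbb{C}^{m+1}$, $m\geq1$, with outer unit normal $\nu$ and shape operator $h=d\nu$. Put $T=J\nu$ and let $H=T^{\perp}\subset TM$ be the complex tangent bundle. The Levi form is the Hermitian endomorphism $L$ of $H$ defined by
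\[
\la LX,X\ra=\tfrac12\left(\la hX,X\ra+\la hJX,JX\ra\right).
\]
If $\lambda_1\leq\dots\leq\lambda_m$ are its eigenvalues and $\sigma_j$ is the $j$-th elementary symmetric function, the Levi curvatures of $M$ are
\[
K_j=\binom{m}{j}^{-1}\sigma_j(\lambda_1,\dots,\lambda_m),\qquad 1\leq j\leq m;
\]
see \cite{ML}. For the ordinary principal curvatures, the following result goes back to Liebmann \cite{Li} and S\"uss \cite{S}.

\begin{theorem}\label{classical}
A closed convex hypersurface of Euclidean space on which one elementary symmetric function of the principal curvatures is constant is a round sphere.
\end{theorem}

Alexandrov \cite{A} and Ros \cite{R} later replaced convexity by embeddedness. It is a well-known problem whether the Levi curvatures characterize the sphere in the same way. The classical methods meet three obstacles: the equation $K_j=\mathrm{const}$ is nowhere elliptic, reflections in real hyperplanes do not preserve it, and the Minkowski formula acquires an error term (see \cite{MT2}).

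The known results all impose a symmetry or a further condition on the curvature. Hounie and Lanconelli treated Reinhardt domains in $\mathbb{C}^2$ \cite{HL1} and a class of Reinhardt domains in higher dimensions \cite{HL2}. Martino and Tralli \cite{MT1} treated star-shaped circular domains in $\mathbb{C}^2$. The sphere theorems of Klingenberg \cite{K} and Wang \cite{W} assume that $T$ is a principal direction. Monti and Morbidelli \cite{MoM} assume that $L$ is a multiple of the identity, and Martino and Montanari \cite{MM} assume an inequality between $K_j$ and the mean curvature. As far as we know, the analogue of Theorem \ref{classical} has been open for every $m$ and $j$. We prove it here.

\begin{theorem}\label{main}
Let $M\subset\mathbb{C}^{m+1}$, $m\geq1$, be a smooth closed convex hypersurface. If $K_j$ is constant for one $j\in\{1,\dots,m\}$, then $M$ is a round sphere.
\end{theorem}

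Convexity means only that $h\geq0$. Compactness is needed, because all Levi curvatures of the tube $\{|\operatorname{Re}z|=1\}$ are constant. The problem for nonconvex hypersurfaces is not settled by our argument.

The curvature $K_m$ governs the boundary behavior of the Bergman kernel and of solutions of Fefferman's equation
\[
\mathcal{J}(u):=(-1)^{m+1}\det\begin{pmatrix}u&u_{\bar\beta}\\ u_\alpha&u_{\alpha\bar\beta}\end{pmatrix}=1 .
\]
Theorem \ref{main} therefore has the following consequence.

\begin{corollary}\label{cor}
A smoothly bounded convex domain $\Omega\subset\mathbb{C}^{m+1}$ is a Euclidean ball if either of the following holds.
\begin{enumerate}
\item[(i)] The Bergman kernel on the diagonal, multiplied by $\operatorname{dist}(z,\partial\Omega)^{m+2}$, has the same limit at all boundary points.
\item[(ii)] There is a function $u\in C^2(\overline\Omega)$, positive in $\Omega$, such that $\mathcal{J}(u)=1$ in $\Omega$, while $u=0$ and $|\nabla u|$ is constant on $\partial\Omega$.
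\end{enumerate}
\end{corollary}

Our result is related to the Obata theorems of CR geometry. On the unit sphere, the linearization of $K_j=1$ is $\Delta_b\psi+2m\psi=0$, and $2m$ is the first positive eigenvalue of the sublaplacian $-\Delta_b$. Thus Theorem \ref{main} is a nonlinear counterpart of the equality case in a sharp eigenvalue estimate. Such equality cases were settled by Li and Wang \cite{LW} for the sublaplacian and by Li, Son and Wang \cite{LSW} for the Kohn Laplacian; see Case and Yang \cite{CY} for dimension three. The argument of \cite{LSW} starts from the Bochner formula of Chanillo, Chiu and Yang \cite{CCY}, in which the torsion does not appear explicitly. It then removes the torsion by producing relations, the last of them at a maximum point, that cannot hold together unless the torsion is zero.

Our proof resembles that of \cite{LSW} in outline. The part of the torsion is played by the component $h^-$ of $h|_H$ that anticommutes with $J$, which is the horizontal part of $-\frac12$ times the Lie derivative of $J$ along $T$. We derive a Bochner formula for $h$ with respect to the linearized Levi operator. When $j=m$, this operator has the principal part of $\square_b+\overline\square_b$, up to a constant. The formula contains a derivative of $h$ in the direction $T$, which the operator does not control. We cancel this term by turning the test vector toward $T$. What remains are algebraic inequalities at extremal points, in which $h^-$ is the main unfavorable term.

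Comparing $h$ with multiples of the identity then yields only a pinching estimate. To reach the sphere we compare $h$ with a family of tensors that give $T$ a larger weight than $H$. This is enough when $m\leq2$. When $m\geq3$ we combine it with a second inequality, obtained at the maximum of the largest principal curvature.

The use of extremal principal curvatures goes back to Hilbert and Chern \cite{Ch}. We use the maximum principle for tensors of Hamilton \cite{Ha} in the refined form of Andrews \cite{An}. Huisken and Klingenberg \cite{HK} studied the evolution of $h$ under the flow by $K_1$, and a separate weight on the vertical direction is familiar from the work of Baudoin and Garofalo \cite{BG}.

Section 2 contains the notation and the Bochner formula. In Section 3 we show that $M$ is strictly convex. Section 4 gives the two inequalities at extremal points, and Section 5 combines them to prove Theorem \ref{main} and Corollary \ref{cor}.

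\section{Preliminaries}

From now on $M$ is as in Theorem \ref{main}. At a point farthest from the origin we have $h>0$, so
\[
K_j=c^{\,j}\quad\text{for a constant }c>0 .
\]
Let $\nabla$ be the Levi-Civita connection of $M$. We identify symmetric tensors with endomorphisms. All traces are real, $E^t$ is the transpose of $E$, and $X\otimes Y$ is the map $Z\mapsto\la Y,Z\ra X$. Endomorphisms of $H$ are extended by zero on $T$.

Let $\varphi X$ be the tangential part of $JX$. Then $\varphi$ is skew, $\varphi T=0$, and $\varphi=J$ on $H$. Since $J$ is parallel in $\mathbb{C}^{m+1}$,
\begin{equation}\label{struct}
\nabla_XT=\varphi hX,\qquad(\nabla_X\varphi)Y=\la T,Y\ra hX-\la hX,Y\ra T .
\end{equation}
For a symmetric endomorphism $S$ of $TM$, let $S_H$ be its compression to $H$, and put
\[
S^{\pm}=\tfrac12\left(S_H\pm\varphi^tS\varphi\right).
\]
Then $S^+$ commutes with $\varphi$, $S^-$ anticommutes with $\varphi$, and $L=h^+$. If $S_H\geq0$, then $S^+\pm S^-\geq0$. We often use that
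\begin{equation}\label{herm}
\tr(ES)=\tr(ES^+)\quad\text{if $E:H\to H$ is complex linear.}
\end{equation}
We write $\eta$ for the component of $hT$ in $H$.

Define $F(S)=2\log\sigma_j(S^+)$, where $\sigma_j$ is applied to the $m$ eigenvalues of the Hermitian map $S^+$. Its first derivative at $h$ is $V\mapsto\tr(GV)$. Here $GT=0$, and on the complex eigenline of $L$ belonging to $\lambda_i$ the map $G$ is multiplication by
\[
g_i=\frac{1}{\sigma_j}\frac{\partial\sigma_j}{\partial\lambda_i}.
\]
In particular $G$ commutes with $L$ and $\varphi$. We denote the second derivative of $F$ at $h$ by $F''$.

\begin{lemma}\label{alg}
At every point of $M$ the following hold.
\begin{enumerate}
\item[(i)] $g_1\geq\dots\geq g_m>0$ and $g_1\lambda_1\leq\dots\leq g_m\lambda_m$.
\item[(ii)] $\lambda_1\cdots\lambda_m\leq c^m$ and $\lambda_1+\dots+\lambda_m\geq mc$.
\item[(iii)] $c\tr G\geq\tr(Gh)$ and $\tr(Gh^2)\geq c\tr(Gh)$.
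\item[(iv)] $F''(V,V)\leq0$ for all symmetric $V$. If $L>0$, then also
\[
-F''(V,V)\leq\tr\left(GV^+L^{-1}V^+\right).
\]
\end{enumerate}
The last inequality is algebraic and holds at every positive Hermitian $L$.
\end{lemma}

\begin{proof}
Let $\sigma_k(\lambda|i)$ denote $\sigma_k$ with $\lambda_i$ omitted. Then $g_i=\sigma_{j-1}(\lambda|i)/\sigma_j$ and $g_i\lambda_i=1-\sigma_j(\lambda|i)/\sigma_j$. All the $\lambda_i$ are nonnegative and at least $j$ of them are positive, so (i) follows. Part (ii) is Maclaurin's inequality.

The function $\log\sigma_j$ is concave on positive Hermitian matrices \cite{CNS}. By continuity this gives $F''\leq0$. Since $F(cI)=F(h)$, it also gives $\tr G(cI-h)\geq0$. Next, by \eqref{herm},
\begin{equation}\label{split}
\tr(Gh^2)=\tr(GL^2)+\tr\left(G(h^-)^2\right)+\la G\eta,\eta\ra .
\end{equation}
Chebyshev's inequality, (i) and (ii) give $\sum g_i\lambda_i^2\geq c\sum g_i\lambda_i$. This proves (iii).

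Finally, let $E=L^{-1/2}V^+L^{-1/2}$ and $L_\tau=L^{1/2}e^{\tau E}L^{1/2}$. The function $\sigma_j(L_\tau)$ is the complex trace of $(\Lambda^jL)(\Lambda^je^{\tau E})$. It is therefore a sum of exponentials in $\tau$ with positive coefficients, and its logarithm is convex. At $\tau=0$ the first two derivatives of $L_\tau$ are $V^+$ and $V^+L^{-1}V^+$, which proves the last inequality.
\end{proof}

On functions and tensors we use the operator
\[
\cL=\sum_{a,b}\la Ge_a,e_b\ra\nabla^2_{e_a,e_b},
\]
where $\{e_a\}$ is an orthonormal frame. Here is the Bochner formula.

\begin{proposition}\label{bochner}
Let $e\in T_pM$, and put
\[
C=\nabla_eh,\qquad w=\varphi he,\qquad V=C-\eta\otimes w-w\otimes\eta .
\]
Then
\begin{equation}\label{first}
\tr(GC)=2\la Gw,\eta\ra
\end{equation}
and
\begin{equation}\label{second}
\begin{split}
\la(\cL h)e,e\ra={}&-F''(V,V)+4\la CGw,T\ra+2\big\la G\eta,\ \la he,T\ra he+\varphi Ce\big\ra\\
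&+2\la Gw,hw\ra-2\la hT,T\ra\la Gw,w\ra\\
&+|he|^2\tr(Gh)-\la he,e\ra\tr(Gh^2).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Let $\gamma$ be the geodesic with $\gamma'(0)=e$, and identify the tangent spaces along $\gamma$ by parallel transport. Put $w=\varphi h\gamma'$ and $R=w\otimes T-T\otimes w$ along $\gamma$. By \eqref{struct},
\[
T'=RT=w,\qquad\varphi'=[R,\varphi].
\]
Hence the orthogonal maps $O$ defined by $O'=RO$ and $O(0)=I$ carry $T$ and $\varphi$ at $p$ to $T$ and $\varphi$ along $\gamma$. It follows that $F(O^{-1}hO)$ is constant, where $F$ is now a fixed function on the symmetric endomorphisms of $T_pM$. At $p$ we have
\begin{align*}
(O^{-1}hO)'&=C+[h,R],\\
(O^{-1}hO)''&=\nabla^2_{e,e}h+2[C,R]+[h,R']+[[h,R],R].
\end{align*}
The first of these has the same compression to $H$ as $V$. Moreover $R'=w'\otimes T-T\otimes w'$, where
\[
w'=\la he,T\ra he-|he|^2T+\varphi Ce .
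\]
Since $GT=0$, for any symmetric $S$ and any vector $v$,
\[
\tr\left(G[S,v\otimes T-T\otimes v]\right)=-2\la Gv,ST\ra .
\]
This gives \eqref{first}. Using $R^2=-w\otimes w-|w|^2T\otimes T$, we also find
\[
\tr\left(G[[h,R],R]\right)=2\la hT,T\ra\la Gw,w\ra-2\la Gw,hw\ra .
\]
The second derivative of $F(O^{-1}hO)$ vanishes, so
\begin{align*}
\tr(G\nabla^2_{e,e}h)={}&-F''(V,V)+4\la CGw,T\ra+2\la Gw',\eta\ra\\
&+2\la Gw,hw\ra-2\la hT,T\ra\la Gw,w\ra .
\end{align*}
Now \eqref{second} follows from Simons' identity
\[
\la(\nabla^2_{X,X}h)e,e\ra=\la(\nabla^2_{e,e}h)X,X\ra+|he|^2\la hX,X\ra-\la he,e\ra|hX|^2 .\qedhere
\]
\end{proof}

We apply this formula through the following second derivative test.

\begin{lemma}\label{test}
Let $B$ be a smooth symmetric tensor with $B\geq0$ near $p$, and suppose that $Be=0$ for a nonzero $e\in T_pM$. Put $ZX=(\nabla_XB)e$. Then $Z^te=0$, and every endomorphism $\zeta$ of $T_pM$ satisfies
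\[
\cQ(\zeta):=\la(\cL B)e,e\ra+4\tr(GZ^t\zeta)+2\tr(G\zeta^tB\zeta)\geq0 .
\]
If $B\leq0$ instead, then $Z^te=0$ and $\cQ(\zeta)\leq0$.
\end{lemma}

\begin{proof}
Along the geodesic $\exp_p(\tau X)$, in a parallel frame, the function $\la B(e+\tau\zeta X),e+\tau\zeta X\ra$ has an extremum at $\tau=0$. Its first derivative there is $\la ZX,e\ra$. Sum its second derivatives over an orthonormal eigenbasis of $G$, with the eigenvalues as weights.
\end{proof}

\section{Strict convexity}

The next proposition is a constant rank theorem in the spirit of \cite{CF,BiG}. Since $\cL$ is degenerate, we give a proof.

\begin{proposition}\label{strict}
We have $h>0$ on $M$.
\end{proposition}

\begin{proof}
Let $k_1\geq0$ be the smallest principal curvature. We claim that there is a constant $c_0$ with the following property: if $\phi$ is smooth, $\phi\leq k_1$ near $p$, and $\phi(p)=k_1(p)$, then
\begin{equation}\label{visc}
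\cL\phi\leq c_0\left(k_1+|\nabla\phi|\right)\quad\text{at }p .
\end{equation}

For $0<\delta\leq1$ and symmetric $S$, put $N(S)=\tr\left(GS^+(L+\delta)^{-1}S^+\right)$. By compactness, $N(S)\geq c_1|S^+|^2$ with $c_1>0$ independent of $\delta$ and of the point. The derivatives of $F$ at $h+\delta I$ differ from those at $h$ by $O(\delta)$. Applying the last inequality of Lemma \ref{alg} at $L+\delta$, we get $-F''(S,S)\leq(1+O(\delta))N(S)$. We fix $\delta$ so small that
\[
-F''(S,S)\leq2N(S)\quad\text{on }M .
\]

Apply Lemma \ref{test} to $B=h-\phi I$ and a unit null vector $e$ at $p$. By the Codazzi equation, $Z=C-e\otimes\nabla\phi$, and hence $Ce=\nabla\phi$. Since $he=k_1e$, formula \eqref{second} gives
\[
\la(\cL h)e,e\ra=-F''(C,C)+O\left(k_1+|\nabla\phi|\right).
\]
Take $\zeta=-(L+\delta)^{-1}C^+$, which is uniformly bounded. By \eqref{herm} and the inequality $B^+\leq L+\delta$,
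\[
\tr(GZ^t\zeta)=-N(C)+O(|\nabla\phi|),\qquad\tr(G\zeta^tB\zeta)\leq N(C).
\]
Therefore $0\leq\cQ(\zeta)\leq-\cL\phi+O(k_1+|\nabla\phi|)$, which is \eqref{visc}.

Suppose now that the closed set $\Gamma=\{k_1=0\}$ is not empty. Consider a closed coordinate ball that meets $\Gamma$ only at a boundary point $p$. Let $r$ be a defining function of the ball, positive inside. We show that $dr(p)$ vanishes on $H$.

If it does not, then for large $n$ the function $v=e^{nr}-1$ satisfies $\cL v>c_0(|v|+|\nabla v|)$ on a small compact neighborhood $U$ of $p$. On $\partial U\cap\{v\geq0\}$ we have $k_1>0$. Hence, for small $\tau>0$, the function $k_1-\tau v$ is positive on $\partial U$. It vanishes at $p$, so it attains a minimum $-a\leq0$ at an interior point of $U$. At that point $0\leq k_1\leq\tau v$, and \eqref{visc} with $\phi=\tau v-a$ contradicts the choice of $v$.

Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo} says that a closed set is invariant under the flow of any smooth vector field that is tangent to all such exterior balls at their points of contact. So $\Gamma$ is invariant under the flows of all sections of $H$. For a section $X$ of $H$, \eqref{struct} gives $\la[X,\varphi X],T\ra=-2\la LX,X\ra$, and $L\neq0$ everywhere. Thus $H$ is bracket generating, and $\Gamma=M$ by Chow's theorem. This is impossible, because $h>0$ at some point.
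\end{proof}

\section{The curvature estimates}

Both estimates come from one computation. The term $-T\otimes y$ in $\zeta_0$ below is chosen to cancel $\la CGw,T\ra$ in \eqref{second}.

\begin{lemma}\label{comp}
Let $\kappa$ be a constant. Suppose that $B=h-I-\kappa\,T\otimes T$ is semidefinite near $p$ and has a null vector $e=x+sT$ at $p$, where $x\in H$. Put $y=\varphi x$ and $b=B_H$. For $\mu\in\mathbb{R}$ let $\zeta_0=-T\otimes y+\mu s\varphi$. Then
\begin{equation}\label{Q0}
\begin{split}
\cQ(\zeta_0)={}&-F''(V,V)-(2+4\mu)\la Gx,bx\ra+(2-8\kappa)\la Gy,by\ra\\
&-8\kappa\la Gy,y\ra-2\kappa\la Gby,by\ra+|x|^2\tr G(h-h^2)+s^2D,
\end{split}
\end{equation}
where $V=C-\eta\otimes y-y\otimes\eta$ and
\[
D=\left((1+\kappa)^2-4\mu\kappa\right)\tr(Gh)-(1-\kappa)\tr(Gh^2)+2\mu^2\tr(Gb).
\]
\end{lemma}

\begin{proof}
The equation $Be=0$ gives
\[
he=e+\kappa sT,\qquad w=y,\qquad s\eta=-bx .
\]
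By \eqref{struct} and the Codazzi equation,
\begin{equation}\label{Z}
Z=C-\kappa s\,\varphi h+\kappa\,T\otimes hy .
\end{equation}
Thus $Z^te=0$ becomes $Ce=-2\kappa s\,hy$. Differentiating \eqref{struct} once more gives
\[
\nabla^2_{X,X}T=\la T,hX\ra hX-|hX|^2T+\varphi(\nabla_Xh)X .
\]
Taking the trace with $G$, and using the Codazzi equation and \eqref{first} in the direction $y$, we obtain
\[
\la\cL T,e\ra=\la G\eta,x\ra-s\tr(Gh^2)-2\la G\eta,\varphi hy\ra .
\]
Also $\la\cL(T\otimes T)e,e\ra=2\la Ghy,hy\ra+2s\la\cL T,e\ra$. We subtract $\kappa$ times this from \eqref{second}. The terms containing $\la G\eta,\varphi hy\ra$ cancel, and
\begin{align*}
\la(\cL B)e,e\ra={}&-F''(V,V)+4\la CGy,T\ra+2s\la G\eta,x\ra\\
&+2\la Gy,hy\ra-2\la hT,T\ra\la Gy,y\ra-2\kappa\la Ghy,hy\ra\\
&+|x|^2\tr G(h-h^2)+s^2\left[(1+\kappa)^2\tr(Gh)-(1-\kappa)\tr(Gh^2)\right].
\end{align*}
Since $\varphi G$ is skew and $C$ is symmetric, $\tr(GC\varphi)=0$. Hence
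\begin{align*}
\tr(GZ^t\zeta_0)&=-\la CGy,T\ra-\kappa\la Gy,hy\ra-\mu\kappa s^2\tr(Gh),\\
\tr(G\zeta_0^tB\zeta_0)&=\left(\la hT,T\ra-1-\kappa\right)\la Gy,y\ra+2\mu s\la G\eta,x\ra+\mu^2s^2\tr(Gb).
\end{align*}
Insert the last three formulas in the definition of $\cQ$, and substitute $s\eta=-bx$ and $h_H=I+b$. This gives \eqref{Q0}.
\end{proof}

We first bound the curvature from above.

\begin{proposition}\label{upper}
Suppose that $h\geq I$ on $M$, and let $\rho$ be the maximum over $M$ of the largest principal curvature. Then
\[
m\left(\frac1c-\frac1\rho\right)\leq\min\left\{\rho-1,\ 2(c^m-1)\right\}.
\]
\end{proposition}

\begin{proof}
On the dilated hypersurface $\rho M$ we have $h\leq I$, with a unit null vector $e$ of $h-I$ at some point. Use Lemmas \ref{test} and \ref{comp} there, with $\kappa=\mu=0$. Since $F''\leq0$ and
\[
\la Gy,by\ra-\la Gx,bx\ra=2\la Gy,h^-y\ra,
\]
we get $\tr G(h-h^2)\leq4g_1\|h^-\|$, where $\|\cdot\|$ is the operator norm. At the corresponding point of $M$ this reads
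\[
\tr G(\rho h-h^2)\leq4\rho g_1\|h^-\| .
\]
From $I\leq h\leq\rho I$ we have $\rho h-h^2\geq\rho I-h$. By Lemma \ref{alg}, $\rho\geq c$ and $\tr(Gh)\geq2mg_1\lambda_1\geq2mg_1$, and so
\[
\tr G(\rho h-h^2)\geq\left(\frac\rho c-1\right)\tr(Gh)\geq2mg_1\left(\frac\rho c-1\right).
\]
Therefore $m(1/c-1/\rho)\leq2\|h^-\|$.

It remains to estimate $h^-=(h-I)^-$. Since $0\leq h-I\leq(\rho-1)I$, we have $2\|h^-\|\leq\rho-1$. We also have $\|h^-\|\leq\|(h-I)^+\|=\lambda_m-1$, and $\lambda_m\leq\lambda_1\cdots\lambda_m\leq c^m$.
\end{proof}

The second estimate concerns a point where $h$ touches a lower barrier. We write $[a]_+=\max\{a,0\}$.

\begin{proposition}\label{lower}
Let $c>1$ and $0\leq t\leq\min\{2(1-1/c),\,2/5\}$. Suppose that
\[
B=h-I-\tfrac t4\,T\otimes T\geq0
\]
on $M$, and that $B$ has a nonzero null vector at $p$. At $p$ put
\[
\Sigma=\sum_{i=1}^m(\lambda_i-1),\qquad\beta=\lambda_m-1,\qquad\chi=\frac{\beta^3}{2(1+\beta)^2}.
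\]
Then
\begin{align}
\Sigma&\leq(1+t)\chi+\left[(1-t)^2-t\right]_+,\label{low1}\\
\Sigma&\leq3\chi+\left[2(1-t)\beta-t\right]_+.\label{low2}
\end{align}
\end{proposition}

\begin{proof}
We use Lemma \ref{comp} with $\kappa=t/4$ and $\mu=1/2$. Note that $b\geq0$, $L\geq I$ and $b^+=L-I$.

\smallskip
\noindent\emph{Step 1: the term $F''$.}
Let $\xi=-\frac12L^{-1}V^+$, a complex linear endomorphism of $H$. The maps $G$, $L$, $b^+$ and $\varphi$ commute, $\varphi$ is skew, and $V^+$ is symmetric. By \eqref{herm}, it follows that
\[
\tr(Gh\varphi^t\xi)=0,\qquad\tr(G\varphi^tb\,\xi)=0 .
\]
Using \eqref{Z}, and then $C=V+\eta\otimes y+y\otimes\eta$, we obtain
\begin{align*}
\cQ(\zeta_0+\xi)-\cQ(\zeta_0)&=4\tr(GC\xi)-4\la\eta,\xi Gy\ra+2\tr(G\xi^tb^+\xi)\\
&=-8\tr(G\xi^tL\xi)+4\la y,\xi G\eta\ra+2\tr\left(G\xi^t(L-I)\xi\right).
\end{align*}
By Lemma \ref{alg}(iv), $-F''(V,V)\leq4\tr(G\xi^tL\xi)$. Since $L\geq I$, the Cauchy--Schwarz inequality gives
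\[
\cQ(\zeta_0+\xi)-\cQ(\zeta_0)-F''(V,V)\leq-4\tr(G\xi^t\xi)+4\la y,\xi G\eta\ra\leq|x|^2\la G\eta,\eta\ra .
\]
Moreover $\tr G(h-h^2)+\la G\eta,\eta\ra=-\tr G(b+b^2)$. We now combine $\cQ(\zeta_0+\xi)\geq0$ with \eqref{Q0} and discard $-2\kappa\la Gby,by\ra$. The result is
\begin{equation}\label{key}
0\leq-4\la Gx,bx\ra+(2-2t)\la Gy,by\ra-2t\la Gy,y\ra-|x|^2\tr G(b+b^2)+s^2D .
\end{equation}

\smallskip
\noindent\emph{Step 2: the sign of $D$.}
Put $\kappa_0=(c-1)/(2c)$, so that $0\leq\kappa\leq\kappa_0$. Lemma \ref{alg}(iii) gives $\tr(Gb)\leq2\kappa_0\tr(Gh)$ and $\tr(Gh^2)\geq c\tr(Gh)$. Hence
\[
\frac{D}{\tr(Gh)}\leq1+\kappa^2-(1-\kappa)c+\kappa_0 .
\]
The right side increases with $\kappa$. At $\kappa=\kappa_0$ it equals $\kappa_0\left(\kappa_0-(c-1)\right)<0$. Thus $D<0$. By \eqref{key} we have $x\neq0$, and we may normalize $|x|=1$ and drop the term $s^2D$.

\smallskip
\noindent\emph{Step 3: the horizontal terms.}
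Inequality \eqref{key} is homogeneous in $G$, so we may divide $G$ by $g_1$. Lemma \ref{alg}(i) then says that
\[
1/\lambda_i\leq g_i\leq1 .
\]
Put
\[
\alpha=\la Gy,y\ra\in(0,1],\qquad q_\pm=\la Gy,b^\pm y\ra,\qquad d=|G^{1/2}b^-y| .
\]
Then $\la Gy,by\ra=q_++q_-$ and $\la Gx,bx\ra=q_+-q_-$. Since $x$ and $y$ are orthonormal and $|G^{1/2}b^-x|=d$,
\[
\tr G(b+b^2)=2\sum_ig_i\lambda_i(\lambda_i-1)+\tr\left(G(b^-)^2\right)\geq2\Sigma+2d^2 .
\]
So \eqref{key} yields
\begin{equation}\label{star}
\Sigma+d^2+t\alpha\leq(1+t)(q_--q_+)+2(1-t)q_- .
\end{equation}
To estimate $q_--q_+$, let $z=x-Gx$. We have $0\leq b\leq2b^+$ and $0\leq1-g_i\leq(\lambda_i-1)/\lambda_i$, so
\[
q_--q_+=\la z,bx\ra-\la x,bx\ra\leq\tfrac14\la z,bz\ra\leq\tfrac12\la z,b^+z\ra\leq\chi .
\]
Because $q_-\leq\sqrt\alpha\,d$, we have $2(1-t)q_--d^2\leq(1-t)^2\alpha$. With \eqref{star} this gives \eqref{low1}. The right side of \eqref{star} also equals $(3-t)(q_--q_+)+2(1-t)q_+$, and $q_+\leq\alpha\beta$. This gives \eqref{low2}.
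\end{proof}

\section{Proof of the Main Theorem}

After a dilation we may assume that $K_j=1$. For $0<k\leq1$ define
\[
t(k)=\min\left\{2(1-k),\tfrac25\right\},\qquad P_k=k\left(I+\tfrac{t(k)}4\,T\otimes T\right).
\]
By Proposition \ref{strict}, $h\geq P_k$ on $M$ when $k$ is small. Let $k$ be the largest number in $(0,1]$ with this property.

\begin{lemma}\label{one}
If $k=1$, then $M$ is a round sphere.
\end{lemma}

\begin{proof}
We have $h\geq I$, hence $L\geq I$, and $K_j=1$ forces $L=I$. The nonnegative tensor $h-I$ then has trace zero on $H$, so $h=I+a\,T\otimes T$ for a function $a$. For $X,Y\in H$, \eqref{struct} gives
\[
(\nabla_Xh)Y=a\la\varphi X,Y\ra T .
\]
The left side is symmetric in $X$ and $Y$ by the Codazzi equation, while the right side is skew. Thus $a=0$ and $h=I$.
\end{proof}

Suppose from now on that $k<1$. By maximality, $h-P_k$ has a nonzero null vector at some point. We replace $M$ by $kM$. Then $c=1/k>1$, and the hypotheses of Proposition \ref{lower} hold at a point $p$ with
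\[
t=\min\left\{2(1-1/c),\tfrac25\right\}.
\]
In particular $h\geq I$, so Proposition \ref{upper} applies as well. By Lemma \ref{alg}(ii),
\[
0<\beta\leq\Sigma,\qquad m(c-1)\leq\Sigma .
\]

\begin{lemma}\label{pinch}
We have $t=2(1-1/c)<2/5$ and $m(c-1)<4/3$. If $m\geq3$, then $c<8/7$ and $t<1/4$.
\end{lemma}

\begin{proof}
The function $r^3/(1+r)^2$ has derivative in $(0,1)$ for $r>0$. Hence
\[
\Phi(r)=r-\frac{7}{10}\,\frac{r^3}{(1+r)^2}
\]
is strictly increasing on $[0,\infty)$, with $\Phi(0)=0$. Since $\beta\leq\Sigma$ and $t\leq2/5$, inequality \eqref{low1} gives
\[
0<\Phi(\Sigma)\leq\left[(1-t)^2-t\right]_+ .
\]
The right side vanishes when $t=2/5$, so $t<2/5$. It is at most $1$, while $\Phi(4/3)=36/35$, so $\Sigma<4/3$.

If $m\geq3$ and $c\geq8/7$, then $\Sigma\geq3/7$ and $t\geq1/4$. The right side is then at most $5/16$, whereas $\Phi(3/7)>2/5$. This is a contradiction.
\end{proof}

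\begin{lemma}\label{levi}
We have $\lambda_m<1/(1-t)$ on $M$.
\end{lemma}

\begin{proof}
By Lemma \ref{pinch}, $1/c=1-t/2$. If $m\leq2$, then
\[
\lambda_m\leq c^2=(1-t/2)^{-2}<(1-t)^{-1}.
\]

Let $m\geq3$ and put $u=1-1/\rho$. Since $\lambda_m\leq\rho$, it suffices to show that $u<t$. Proposition \ref{upper} says that
\begin{equation}\label{two}
m\left(u-\frac t2\right)\leq\frac{u}{1-u},\qquad m\left(u-\frac t2\right)\leq2(c^m-1).
\end{equation}
Let $u_*=1/2$ if $m=3$, and $u_*=1-2/m$ if $m\geq4$. We claim that $u\leq u_*$. When $m=3$, the second inequality in \eqref{two} gives
\[
u\leq\tfrac18+\tfrac23\left((8/7)^3-1\right)<\tfrac12 .
\]
When $m\geq4$, the same inequality gives $u\leq1-2/m$ provided that $2c^{m+1}\leq m$. For $4\leq m\leq8$ this condition follows from $2(8/7)^5<4$ by induction, because $(m+1)/m\geq8/7$ for $m\leq7$. For $m\geq9$, Lemma \ref{pinch} gives
\[
2c^{m+1}\leq\tfrac{16}{7}\,e^{m(c-1)}\leq\tfrac{16}{7}\,e^{4/3}<9 .
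\]
The claim follows.

Now consider the concave function $\Psi(v)=m(v-t/2)(1-v)-v$. The first inequality in \eqref{two} says that $\Psi(u)\leq0$. Since $m\geq3$ and $t<1/4$, the number $\gamma=\frac m2(1-t)-1$ is positive. We compute
\[
\Psi(t)=t\gamma>0,\qquad
\Psi(u_*)=\begin{cases}\gamma/2>0,&m=3,\\ u_*-t>0,&m\geq4.\end{cases}
\]
Hence $\Psi>0$ on $[t,u_*]$. As $u\leq u_*$, we conclude that $u<t$.
\end{proof}

We can now reach a contradiction. At $p$, Lemma \ref{levi} says that $\beta/(1+\beta)<t$, or equivalently $(1-t)\beta<t$. Therefore
\[
\chi\leq\tfrac12t^2\beta,\qquad\left[2(1-t)\beta-t\right]_+\leq(1-t)\beta .
\]
Inequality \eqref{low2} then gives
\[
\beta\leq\Sigma\leq\left(1-t+\tfrac32t^2\right)\beta<\beta,
\]
because $\beta>0$ and $0<t<2/3$. So $k=1$, and Theorem \ref{main} follows from Lemma \ref{one}.

\begin{proof}[Proof of Corollary \ref{cor}]
In case (i) we use H\"ormander's theorem \cite[Theorem 3.5.1]{Ho}: at a strictly pseudoconvex boundary point, the limit in question is a positive dimensional constant times $K_m$. So $K_m$ is constant on the nonempty open set $\{K_m>0\}$. That set is then also closed, and $K_m$ is constant on $\partial\Omega$.

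In case (ii), expanding the determinant where $u=0$ gives
\[
\mathcal{J}(u)=K_m\left(|\nabla u|/2\right)^{m+2}\quad\text{on }\partial\Omega,
\]
so again $K_m$ is constant. In both cases Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{MoM}

\bibitem[A]{A} A. D. Alexandrov, \emph{Uniqueness theorems for surfaces in the large. V}, Vestnik Leningrad. Univ. \textbf{13} (1958), no. 19, 5--8.

\bibitem[An]{An} B. Andrews, \emph{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. \textbf{608} (2007), 17--33.

\bibitem[BG]{BG} F. Baudoin and N. Garofalo, \emph{Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries}, J. Eur. Math. Soc. \textbf{19} (2017), 151--219.

\bibitem[BiG]{BiG} B. Bian and P. Guan, \emph{A microscopic convexity principle for nonlinear partial differential equations}, Invent. Math. \textbf{177} (2009), 307--335.

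\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem[CF]{CF} L. Caffarelli and A. Friedman, \emph{Convexity of solutions of semilinear elliptic equations}, Duke Math. J. \textbf{52} (1985), 431--456.

\bibitem[CNS]{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem[CY]{CY} J. S. Case and P. Yang, \emph{The Lichnerowicz--Obata theorem for the Kohn Laplacian in three dimensions}, arXiv:2006.05950.

\bibitem[CCY]{CCY} S. Chanillo, H.-L. Chiu and P. Yang, \emph{Embeddability for 3-dimensional Cauchy--Riemann manifolds and CR Yamabe invariants}, Duke Math. J. \textbf{161} (2012), 2909--2921.

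\bibitem[Ch]{Ch} S.-S. Chern, \emph{Some new characterizations of the Euclidean sphere}, Duke Math. J. \textbf{12} (1945), 279--290.

\bibitem[Ha]{Ha} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem[Ho]{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem[HL1]{HL1} J. Hounie and E. Lanconelli, \emph{An Alexandrov type theorem for Reinhardt domains of $\mathbb{C}^2$}, Contemp. Math. \textbf{400} (2006), 129--146.

\bibitem[HL2]{HL2} J. Hounie and E. Lanconelli, \emph{A sphere theorem for a class of Reinhardt domains with constant Levi curvature}, Forum Math. \textbf{20} (2008), 571--586.

\bibitem[HK]{HK} G. Huisken and W. Klingenberg, \emph{Flow of real hypersurfaces by the trace of the Levi form}, Math. Res. Lett. \textbf{6} (1999), 645--661.

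\bibitem[K]{K} W. Klingenberg, \emph{Real hypersurfaces in K\"ahler manifolds}, Asian J. Math. \textbf{5} (2001), 1--17.

\bibitem[LSW]{LSW} S.-Y. Li, D. N. Son and X. Wang, \emph{A new characterization of the CR sphere and the sharp eigenvalue estimate for the Kohn Laplacian}, Adv. Math. \textbf{281} (2015), 1285--1305; arXiv:1308.3403.

\bibitem[LW]{LW} S.-Y. Li and X. Wang, \emph{An Obata-type theorem in CR geometry}, J. Differential Geom. \textbf{95} (2013), 483--502.

\bibitem[Li]{Li} H. Liebmann, \emph{\"Uber die Verbiegung der geschlossenen Fl\"achen positiver Kr\"ummung}, Math. Ann. \textbf{53} (1900), 81--112.

\bibitem[MM]{MM} V. Martino and A. Montanari, \emph{Integral formulas for a class of curvature PDE's and applications to isoperimetric inequalities and to symmetry problems}, Forum Math. \textbf{22} (2010), 255--267.

\bibitem[MT1]{MT1} V. Martino and G. Tralli, \emph{A Jellett type theorem for the Levi curvature}, J. Math. Pures Appl. \textbf{108} (2017), 869--884.

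\bibitem[MT2]{MT2} V. Martino and G. Tralli, \emph{On the Minkowski formula for hypersurfaces in complex space forms}, Int. Math. Res. Not. (2020).

\bibitem[ML]{ML} A. Montanari and E. Lanconelli, \emph{Pseudoconvex fully nonlinear partial differential operators: strong comparison theorems}, J. Differential Equations \textbf{202} (2004), 306--331.

\bibitem[MoM]{MoM} R. Monti and D. Morbidelli, \emph{Levi umbilical surfaces in complex space}, J. Reine Angew. Math. \textbf{603} (2007), 113--131.

\bibitem[R]{R} A. Ros, \emph{Compact hypersurfaces with constant higher order mean curvatures}, Rev. Mat. Iberoamericana \textbf{3} (1987), 447--453.

\bibitem[S]{S} W. S\"uss, \emph{Zur relativen Differentialgeometrie V}, T\^ohoku Math. J. \textbf{31} (1929), 202--209.

\bibitem[W]{W} X. Wang, \emph{An integral formula in K\"ahler geometry with applications}, Commun. Contemp. Math. \textbf{19} (2017), 1650063.

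\end{thebibliography}
\end{document}
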